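\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ch}{\operatorname{ch}_2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On bisecants of $(n,3)$-arcs in planes of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
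A point set of $\PG(2,q)$, $q>3$, with no four collinear points has at most $2q+1$ points, by a theorem of Thas. Blokhuis asked whether the coefficient $2$ can be lowered. We answer this for planes of prime order: there is an absolute constant $c>0$ such that, for every large prime $p$, such a set in $\PG(2,p)$ has at most $(2-c)p$ points.

A set of nearly $2p$ points would have few bisecants. We encode them in a polynomial and differentiate it. Combined with Bogomolov's inequality, this gives a linear differential system of rank at most three, which we rule out by studying its curvature. As an application we improve the upper bound on the length of almost MDS codes over prime fields.
\end{abstract}

\section{Introduction}

An \emph{$(n,3)$-arc} of $\PG(2,q)$ is a set of $n$ points meeting every line in at most three points. The largest possible $n$ is denoted by $m_3(2,q)$. Lines containing $0$, $1$, $2$ or $3$ points of the arc are called \emph{external lines}, \emph{tangents}, \emph{bisecants} and \emph{trisecants}. The letter $p$ always denotes a prime.

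Counting along the lines through a point gives Barlotti's bound $m_3(2,q)\le 2q+3$, see \cite{Bar}. Thas \cite{Thas} improved it to $2q+1$ for $q>3$. Polynomial methods have led to strong results on arcs of higher degree, see \cite{Ball} by Ball and \cite{BBM} by Ball, Blokhuis and Mazzocca, but in degree three they do not lower the main term $2q$. In the other direction, elliptic curves give examples with about $q+2\sqrt q$ points. Blokhuis \cite{Blo} asked whether $m_3(2,q)/q$ can be bounded away from $2$, or away from $1$. For this problem see also the survey \cite{BH} by Ball and Hirschfeld. We settle the first question for prime orders.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that $m_3(2,p)\le(2-c)p$ for every sufficiently large prime $p$.
\end{theorem}

One step of our proof resembles an idea of Csajb\'ok \cite[Section 2]{Cs}. He attaches to a point of a R\'edei type blocking set a polynomial of degree $q-1$ which records the lines through that point. If the point is on at most one bisecant, then the polynomial is an explicit combination of powers $(Y-m)^{q-1}$, and its derivative locates the bisecant. We use the same kind of formula at the points of a large $(n,3)$-arc, where the tangents and bisecants are again the exceptional lines. These local polynomials are the restrictions of one polynomial $\mu$ on the dual plane. We differentiate them in Section \ref{curv}.

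The main new step is in Section \ref{conn}. Since $\mu$ takes only the values $0$ and $1$ at almost all rational points, it defines differential operators on the ideal of the external lines. These lines make up only a third of all lines, which forces the operators to preserve a vector bundle of rank at most three. In Section \ref{ranks} we show that no such bundle exists. Section \ref{codes} contains the application to codes.

Several tools are borrowed. The vector field $\theta$ below is the one whose invariant curves are the Frobenius nonclassical curves of Hefez and Voloch \cite{HV}. Differentiating a polynomial attached to a maximal arc goes back to \cite{BBM}. Bogomolov's inequality is a standard tool for finite point sets, see \cite{Laz}, and our slope argument is the one behind the Grauert--M\"ulich theorem, see \cite[Chapter 3]{HL}. Lemma \ref{curve} is in the spirit of the work of Green and Tao \cite{GT} on sets with few ordinary lines.

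\section{The polynomial of the tangents and bisecants}

Until the end of Section \ref{ranks} we assume that Theorem \ref{main} is false. Then there is a sequence of primes $p\to\infty$ and of $(n,3)$-arcs $\cK\subset\PG(2,p)$ with
\[n=2p+3-t,\qquad t=o(p).\]
Fix a non-principal ultrafilter on the index set. Every object below is a sequence, and every assertion is meant to hold on a set of indices in the ultrafilter. The symbols $o$ and $O$ refer to limits along it. Estimates involving a point $P\in\cK$ are uniform in $P$.

Geometry takes place over $k=\overline{\mathbb F}_p$, and a point or line is \emph{rational} if it is defined over $\Fp$. A polynomial, curve or effective divisor is \emph{small} if its degree is $o(p)$. A rational function is small if it is a quotient of small polynomials. The small functions in $k(x,y)$ form a field $F$ of characteristic zero. It is closed under $\partial_x$ and $\partial_y$, and its field of constants is algebraically closed. A small curve contains $o(p)$ lines and $o(p^2)$ rational points.

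For $P\in\cK$ we have $\sum_{\ell\ni P}(3-|\ell\cap\cK|)=t$. Hence at most $t$ tangents and bisecants pass through $P$.

We pass to the dual plane, where $P$ becomes a line $L_P$. Choose affine coordinates $x,y$ over $\Fp$ so that the line at infinity $L_\infty$ is none of the $L_P$, and let $\ell_P(x,y)=0$ be an equation of $L_P$ over $\Fp$. No point lies on more than three of these lines. A point of $\Fp^2$ is \emph{triple} if it lies on three of them and \emph{deficient} if it lies on one or two. The set of points of $\Fp^2$ lying on none is denoted by $Z$.

There are $o(p^2)$ deficient points, so some non-zero small polynomial $A$ vanishes on all of them. Counting incidences gives $2p^2/3+o(p^2)$ triple points and
\[|Z|=p^2/3+o(p^2).\]
At most three lines $L_P$ are vertical. When we restrict to lines we ignore these, write $\tau_P$ for the slope of $L_P$, and use $x$ as a coordinate on it.

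Put
\[u=x-x^p,\qquad v=y-y^p,\qquad \theta=u\partial_x+v\partial_y .\]
Then $\theta u=u$ and $\theta v=v$. We use three elementary facts.
\begin{itemize}
\item A polynomial of degree $j$ vanishing on $\Fp^2$ equals $uB_1+vB_2$ with $\deg B_i\le j-p$.
\item If $\sum u^iv^jh_{ij}=0$ and all $\deg h_{ij}<p$, then all $h_{ij}=0$. The same holds for $\sum u^ih_i(x)$. We call this \emph{separation}.
\item At a point of $\Fp^2$, the linear part of $\theta$ is the Euler vector field centred there. So $\theta$ multiplies a lowest homogeneous term by its degree.
\end{itemize}

\begin{lemma}\label{poly}
Let $\mu=1-\frac13\sum_{P\in\cK}(1-\ell_P^{p-1})$.
\begin{enumerate}
\item $\deg\mu\le p-1$, and $\mu$ equals $1$ on $Z$ and $0$ at the triple points.
\item On $L_P$ we have $v=\tau_Pu$ and $\mu=u\gamma_P$, where $\gamma_P$ is a small function of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 and the relation $v=\tau_Pu$ are clear. Let $z$ run over the deficient points of $L_P$, and let $x_z$ be the abscissa of $z$. On $L_P$,
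\[\mu=\sum_z\mu(z)\bigl(1-(x-x_z)^{p-1}\bigr)=u\sum_z\frac{\mu(z)}{x-x_z}.\]
The first equality holds because both sides have degree less than $p$ and agree on $\Fp$. The sums have at most $t$ terms.
\end{proof}

\begin{lemma}\label{scalar}
Let $N\ne0$ be a polynomial of degree $O(p)$ divided by a small polynomial. Suppose that
\[\theta N=(a+b\mu+u\gamma_1+v\gamma_2)N,\]
where $a,b\ge0$ are fixed integers and $\gamma_1,\gamma_2\in F$. Then $3\mid b$.
\end{lemma}
\begin{proof}
Let $\cA$ be a small reduced curve containing $A=0$ and the affine poles of $N,\gamma_1,\gamma_2$. Removing from $N$ all factors belonging to $\cA$ changes the $\gamma_i$ by small functions with affine poles on $\cA$. So we may assume that $N$ is a polynomial with no component in $\cA$. Then $\lambda=\theta N/N$ has no affine poles, hence it is a polynomial of degree at most $p-1$.

For $z\in\Fp^2$, the value $\lambda(z)$ is the multiplicity of $N$ at $z$, reduced modulo $p$. Let $e(z)\in\{0,\dots,p-1\}$ represent it. Outside $\cA$ we have $e=a$ at triple points and $e=a+b$ on $Z$. By B\'ezout's theorem,
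\[\sum_{z\in\cA\cap\Fp^2}(1+e(z))=o(p^2).\]
By averaging, the points of some $L_P$ contribute only $o(p)$ to this sum. The same holds for some rational line $L$ parallel to $L_P$ and not belonging to $\cK$.

The line $L$ meets each of the $n$ lines of $\cK$ once. So it has $2p/3+o(p)$ triple points and $p/3+o(p)$ points of $Z$. Therefore
\[\sum_{z\in L_P}e(z)=ap+o(p),\qquad \sum_{z\in L}e(z)=ap+bp/3+o(p).\]
A polynomial of degree at most $p-1$ has the same sum on parallel rational lines. So these two integers are congruent modulo $p$, which forces $3\mid b$.
\end{proof}

\section{Arcs, curves and webs}

We need the Chebotarev theorem in the following form, see \cite[Proposition 6.4.8]{FJ}. Consider finitely many separable covers of $\mathbb P^1$ over $\Fp$, of bounded total degree and bounded genus, with joint geometric monodromy group $G$. The Frobenius elements of the unramified rational points lie in one coset of $G$. Each element of this coset occurs, up to conjugacy, for at least $p/|G|-O(\sqrt p)$ points.

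\begin{lemma}\label{curve}
Let $m$ be fixed and let $\Gamma$ be a curve of degree at most $m$ in the plane of $\cK$. Then $|\cK\setminus\Gamma|\ge p/m!-o(p)$. If $m\le3$, then $|\cK\setminus\Gamma|\ge p-o(p)$.
\end{lemma}
\begin{proof}
Lines, and components not defined over $\Fp$, contain $O(1)$ points of $\cK$. We may thus assume that the components $\Gamma_i$ are distinct, defined over $\Fp$ and of degree at least two. If $m\le3$, there is at most one, and Weil's bound applies.

Since $p$ is large, the $\Gamma_i$ are reflexive. So only $O(1)$ tangent lines of branches of $\Gamma$ are flex tangents, are tangent more than once, or contain a singular point. Choose $P\in\cK$ outside these lines and outside the singular locus, and project the normalizations of the $\Gamma_i$ from $P$.

The number of tangents to $\Gamma_i$ through $P$ is the class of $\Gamma_i$, where a tangent at $P$ itself counts twice. Hence some tangent through $P$ touches $\Gamma_i$ at a point other than $P$, unless $\Gamma_i$ is a conic through $P$. The inertia group of this tangent is generated by a transposition of two sheets of $\Gamma_i$. The group $G$ is transitive on the sheets of $\Gamma_i$. So every sheet is moved by a transposition in $G$, except the single sheet of a conic through $P$.

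Take $g$ in the Frobenius coset with as few fixed sheets as possible. If $g$ fixes $i$ and $(ij)\in G$, then $g\cdot(ij)$ fixes neither $i$ nor $j$, and so has fewer fixed sheets. Thus $g$ fixes at most one sheet. It follows that at least $p/m!-O(\sqrt p)$ rational lines through $P$ contain at most one further rational point of $\Gamma$. All but $t$ of them are trisecants, and each such trisecant contains a point of $\cK\setminus\Gamma$ other than $P$.
\end{proof}

Let $\tau$ be an indeterminate, thought of as a slope, and put $\partial=\partial_x+\tau\partial_y$. A \emph{web of order $m$} is a non-zero polynomial $C(x,y,\tau)$ of degree $m$ in $\tau$ and of degree $o(p)$ in $x,y$. The line $L_P$ is a \emph{leaf} of $C$ if $C(x,y,\tau_P)$ vanishes on $L_P$. Non-zero elements of $F[\tau]$ are regarded as webs by clearing denominators.

\begin{lemma}\label{web}
For a web of fixed order $m$, at least $p/m!-o(p)$ of the lines $L_P$ are not leaves. If $m\le3$, at least $p-o(p)$ are not leaves.
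\end{lemma}
\begin{proof}
The factors not involving $\tau$ have $o(p)$ leaves in total. Let $C_1$ be an irreducible factor involving $\tau$. Its leaves are also leaves of $\partial C_1$. If $C_1\nmid\partial C_1$, their resultant in $\tau$ is a non-zero small polynomial vanishing on these leaves, so there are $o(p)$ of them.

If $C_1\mid\partial C_1$, then $\partial C_1=0$, because $\partial$ lowers the degree in $x,y$. This degree is less than $p$, so $C_1=\Gamma_1(\tau,y-\tau x)$ for a polynomial $\Gamma_1$ of total degree $\deg_\tau C_1$. The points $P$ corresponding to leaves of $C_1$ lie on the curve $\Gamma_1=0$. Apply Lemma \ref{curve} to the union of these curves.
\end{proof}

\section{A connection on the ideal of the external lines}\label{conn}

The \emph{slopes} of a torsion-free sheaf of rank $\rho$ on $\mathbb P^2$ are the slopes $s_1\ge\dots\ge s_\rho$ of its Harder--Narasimhan factors, each repeated according to rank. On $\mathbb P^2$ every semistable sheaf is strongly semistable, by Mehta and Ramanathan \cite{MR}. So the following holds in every characteristic.

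\begin{theorem}[see Langer {\cite[Theorems 3.2 and 6.1]{Lan}}]\label{bog}
A torsion-free sheaf on $\mathbb P^2$ with slopes $s_i$ satisfies Bogomolov's inequality $2\ch\le\sum s_i^2$. The slopes of a tensor product of vector bundles are the pairwise sums of their slopes.
\end{theorem}

We identify $\cO(j)$ with $\cO(jL_\infty)$. A rational section of a bundle is \emph{small} if its polar divisor is small.

Suppose that all slopes of a bundle are at most $o(p)$. If a small section is a $k(x,y)$-combination of independent small sections, then the coefficients lie in $F$. This is Cramer's rule in the determinant of the saturated subsheaf they span, since that determinant has degree at most $o(p)$.

\begin{definition}
A \emph{system} consists of the following data.
\begin{itemize}
\item A vector bundle $\cE$ on $\mathbb P^2$ all of whose slopes are $\alpha+o(p)$, where $\alpha\le2p/3+o(p)$ is an integer.
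\item A small divisor $D$, containing $L_\infty$ and $A=0$, and operators $\nabla_x,\nabla_y\colon\cE\to\cE(D)$ satisfying the Leibniz rule for $\partial_x,\partial_y$. They need not commute.
\item A non-zero global section $\sigma$ of $\cE$ such that
\begin{equation}\label{sys}
\nabla_\theta\sigma=\mu\sigma,\qquad\text{where }\nabla_\theta=u\nabla_x+v\nabla_y.
\end{equation}
\end{itemize}
\end{definition}

Comparing lowest terms in \eqref{sys} shows that at $z\in\Fp^2\setminus D$ the multiplicity of $\sigma$ is congruent to $\mu(z)$ modulo $p$. In particular $\sigma$ vanishes on $Z\setminus D$.

\begin{proposition}\label{exist}
There is a system of rank at most two, or a system of rank three with the following additional properties.
\begin{enumerate}
\item $\cE=\cO(\alpha)^3$ with $\alpha=2p/3+o(p)$, and $\nabla_x,\nabla_y$ are given by matrices over $F$.
\item The coordinates $\sigma_1,\sigma_2,\sigma_3$ of $\sigma$ are linearly independent over $F$.
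\item For all but $o(p)$ points $P$, the map $(\sigma_1:\sigma_2:\sigma_3)$ on $L_P$ has degree $2p/3+o(p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The operators.} Put $\delta=\deg A+1$, and let $I_j$ be the space of polynomials of degree at most $j$ vanishing on $Z$. Let $G\in I_j$ with $j+\delta<p$. Then $A\mu G$ vanishes on $\Fp^2$, so
\[A\mu G=uB_x+vB_y,\qquad \deg B_x,\deg B_y\le j+\delta.\]
By separation, $B_x$ and $B_y$ are unique. Define $T_xG=A\partial_xG-B_x$ and $T_yG=A\partial_yG-B_y$. Comparing linear terms at a point of $Z$, where $\mu=1$ and $G=0$, shows that $T_xG,T_yG\in I_{j+\delta}$. In this range of degrees,
\begin{equation}\label{leib}
T_x(hG)=hT_xG+A(\partial_xh)G,\qquad uT_xG+vT_yG=A(\theta-\mu)G,
\end{equation}
and the first rule also holds for $T_y$.

\emph{The sheaves.} The minimal free resolution of the homogeneous ideal of $Z$ gives
\[0\to\bigoplus_{i=1}^l\cO(-b_i)\to\bigoplus_{i=0}^l\cO(-a_i)\to\cI_Z\to0.\]
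With both sequences non-decreasing we have $b_i>a_i$ for $i\ge1$, see \cite[Chapter 3]{Eis}. Let $d=p-o(p)$. Then $a_0\le d$, because $\binom{d+2}2>|Z|$. Define
\[\cE_d=\operatorname{coker}\Bigl(\bigoplus_{b_i\le d}\cO(-b_i)\to\bigoplus_{a_i\le d}\cO(-a_i)\Bigr).\]
There are natural maps $\pi\colon\cE_d\to\cI_Z$ and $\iota\colon\cE_d\to\cE_{d+\delta}$, with $\pi\iota=\pi$, and an exact sequence
\[0\to\bigoplus_{b_i>d}\cO(-b_i)\to\cE_d\oplus\bigoplus_{a_i>d}\cO(-a_i)\to\cI_Z\to0.\]
So $\cE_d$ is torsion-free, and all slopes of $\ker\pi$ and $\ker\iota$ are less than $-d$. Since $b_i>a_i$, the sequence also gives
\begin{equation}\label{chern}
c_1(\cE_d(d))\le d,\qquad 2\ch(\cE_d(d))\ge d^2-2|Z|.
\end{equation}
The sheaf $\cE_d(d)$ is globally generated, so its slopes $s_i$ are non-negative. By Theorem \ref{bog},
\[d^2-2|Z|\le\sum s_i^2\le s_1d.\]
Hence $s_1\ge p/3-o(p)$, and the largest slope $m_d$ of $\cE_d$ satisfies $m_d\ge-2p/3-o(p)$. The top Harder--Narasimhan piece is killed by neither $\pi$ nor $\iota$, so $m_d\le m_{d+\delta}\le0$.

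Suppose that $d+\delta<p$. Express the images under $T_x,T_y$ of the generators of degree at most $d$ in terms of generators, and extend by the Leibniz rule. By \eqref{leib}, relations of degree at most $d$ go to relations of degree at most $d+\delta$. Moreover $\partial_x,\partial_y$ do not increase the order of a pole along $L_\infty$. We obtain operators $T_x,T_y\colon\cE_d\to\cE_{d+\delta}(\delta)$ such that, for local sections $e$,
\begin{equation}\label{leib2}
T_x(he)=hT_xe+A(\partial_xh)\iota e,\qquad u\,\pi T_xe+v\,\pi T_ye=A(\theta-\mu)\pi e,
\end{equation}
and the first rule also holds for $T_y$.

\emph{A stable piece.} Choose $M\to\infty$ with $M\delta=o(p)$, and consider $d=p-j\delta$ for $2\le j\le M$. By monotonicity there are four consecutive values $d_0<d_1<d_2<d_3$ and an integer $\alpha\le2p/3+o(p)$ with $m_{d_i}=-\alpha+o(p)$ for each $i$.

Let $\cG_i\subset\cE_{d_i}$ be the Harder--Narasimhan piece with slopes at least $m_{d_0}-i\delta$. It is non-zero and all its slopes are $-\alpha+o(p)$. The slopes of $\cG_i(d_i)$ are at least $p/3-o(p)$ and their sum is at most $d_i$. So $\cG_i$ has rank at most three.

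We have $\iota\cG_i\subset\cG_{i+1}$. Thus $T_x,T_y$ induce $\cO$-linear maps $\cG_i\to(\cE_{d_{i+1}}/\cG_{i+1})(\delta)$. These vanish, because every slope of the source exceeds every slope of the target.

The map $\iota$ is injective on $\cG_i$. Indeed, a non-zero kernel has slopes below $-d_i$, which would give the image a slope of at least $-\alpha+p/6-o(p)$, more than $m_{d_{i+1}}$. So the four ranks are non-decreasing, and $\cG_i$ and $\cG_{i+1}$ have equal rank for some $i$. The determinant of $\iota\colon\cG_i\to\cG_{i+1}$ then has degree $o(p)$.

Put $d=d_i$, and let $\cG$ be the double dual of $\cG_i$, a vector bundle. The operators $A^{-1}\iota^{-1}T_x$ and $A^{-1}\iota^{-1}T_y$ form a connection on $\cG$ with small polar divisor. Let $\cE=\cG^*$, with the dual connection, and let $\sigma$ be the section given by $\pi\colon\cG\to\cO$. It is non-zero since $\ker\pi$ has slopes below $-d$. The second formula in \eqref{leib2} is \eqref{sys}. So we have a system.

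\emph{Rank three.} Suppose that $\cG$ has rank three. By \eqref{chern}, $\alpha=2p/3+o(p)$ and $(\cE_d/\cG_i)(d)$ has degree $o(p)$. This quotient has non-negative slopes, so its $\ch$ is at most $o(p^2)$. Passing to the double dual does not decrease $\ch$. Hence $2\ch(\cG(d))\ge p^2/3-o(p^2)$, or equivalently
\begin{equation}\label{disc}
\ch(\cG(\alpha))\ge-o(p^2).
\end{equation}

Let $r$ be the maximal number of independent small sections of $\cG(\alpha)$, and let $\cG'\subset\cG$ be the saturated subsheaf they span. By Cramer's rule $\cG'(\alpha)$ embeds in $\cO(o(p))^r$. Choose $j=o(p)$ large compared with all error terms so far, so that $j^2$ also dominates the error in \eqref{disc}. Then $H^2(\cG(\alpha+j))=0$ by the slopes, and Riemann--Roch gives
\[(3-o(1))j^2/2\le h^0(\cG(\alpha+j))=h^0(\cG'(\alpha+j))\le(r+o(1))j^2/2.\]
So $r=3$. Take three independent sections of $\cG(\alpha+j)$ as a frame. In this frame the connection has matrices over $F$, and $\sigma$ has polynomial coordinates of degree at most $\alpha+j$. This gives property 1, with $\alpha+j$ in place of $\alpha$.

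Let $\cM$ be the kernel of $\pi\colon\cG\to\cO$. Its slopes are less than $-d$. A relation over $F$ among the $\sigma_i$ would give a non-zero map $\cO(-\alpha-o(p))\to\cM$, which is impossible. This proves property 2.

The image of $\pi$ is isomorphic to $\cI_Y(-e)$. Here $e$ is the degree of the divisorial part of the zeros of $\sigma$, and $Y$ is the residual finite scheme. As $\deg\cM=-2p+e+o(p)\le-2d$, we get $e=o(p)$, and both slopes of $\cM$ are $-p+o(p)$. By \eqref{disc} and Theorem \ref{bog},
\[e^2-2\operatorname{length}Y=2\ch(\cG)-2\ch(\cM)\ge\tfrac43p^2-2p^2-o(p^2).\]
So $Y$ has length at most $p^2/3+o(p^2)$. But $Y$ contains all but $o(p^2)$ points of $Z$. Hence its part supported on the lines $L_P$ has length $o(p^2)$. Each point lies on at most three of these lines, so $\sigma$ has $o(p)$ zeros on all but $o(p)$ of them. The determinant of the frame is small, and property 3 follows.
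\end{proof}

\section{Curvature along the lines of the arc}\label{curv}

In this section we fix a system of rank at most two, or one of rank three as in Proposition \ref{exist}. In either case rational sections of $\wedge^2\cE$ have coordinates in $k(x,y)$, and the connection on $\wedge^2\cE$ has a matrix over $F$.

Put $\beta=2\alpha-p$, so that $\beta\le p/3+o(p)$. A rational function, on the plane or on a line $L_P$, is \emph{short} if it is a polynomial of degree at most $\beta+o(p)$ divided by a small polynomial. Derivatives of short functions, and combinations of them with small coefficients, are short.

The curvature $R=[\nabla_x,\nabla_y]$ is a small section of $\End\cE$. By \eqref{sys} we have $\sigma\wedge\nabla_\theta\sigma=0$. Since $u$ and $v$ are coprime of degree $p$, there is a section $\Psi$ of $\wedge^2\cE$ with short coordinates such that
\begin{equation}\label{psi}
\sigma\wedge\nabla_x\sigma=-v\Psi,\qquad \sigma\wedge\nabla_y\sigma=u\Psi.
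\end{equation}

\begin{lemma}\label{nonzero}
We have $\Psi\ne0$, so the rank is at least two. Moreover
\begin{equation}\label{key}
\sigma\wedge R\sigma=\nabla_\theta\Psi+2(1-\mu)\Psi,
\end{equation}
and $\sigma\wedge R\sigma\ne0$.
\end{lemma}
\begin{proof}
Write $\sigma=N\sigma_0$, where the polynomial $N$ defines the divisorial zeros of $\sigma$ in the affine plane. Suppose that $\Psi=0$. Then $\nabla_x\sigma_0=\gamma_1\sigma_0$ and $\nabla_y\sigma_0=\gamma_2\sigma_0$, and the poles of $\gamma_1,\gamma_2$ are bounded by $D$. So $\theta N=(\mu-u\gamma_1-v\gamma_2)N$, contradicting Lemma \ref{scalar}.

From \eqref{psi} we obtain
\[\nabla_\theta\Psi+2\Psi=\nabla_x(u\Psi)+\nabla_y(v\Psi)=2\nabla_x\sigma\wedge\nabla_y\sigma+\sigma\wedge R\sigma.\]
Wedging \eqref{sys} with $\nabla_y\sigma$ gives $\nabla_x\sigma\wedge\nabla_y\sigma=\mu\Psi$. This proves \eqref{key}.

If $\sigma\wedge R\sigma=0$, then \eqref{key} shows that $\Psi$ vanishes at the triple points outside a small curve. There are $2p^2/3+o(p^2)$ such points, while a non-zero short function has at most $p^2/3+o(p^2)$ zeros in $\Fp^2$.
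\end{proof}

Put $K=F(\tau)$, $\nabla=\nabla_x+\tau\nabla_y$ and $R_j=\nabla^jR$. Then $R_j$ is a polynomial in $\tau$ of degree at most $j$, whose coefficients are small endomorphisms. By separation we may substitute $\tau=v/u$ in elements of $K$. On $L_P$ this substitution gives $\tau=\tau_P$. From now on we discard the $o(p)$ lines $L_P$ on which one of the small polynomials in use vanishes identically.

A vector of rational functions on $L_P$ is \emph{lacunary} if it equals $uN_1+N_0$, where $N_0$ and $N_1$ have short coordinates.

\begin{lemma}\label{lac}
Let $\nabla_P=\nabla_x+\tau_P\nabla_y-2\gamma_P$, acting on $\wedge^2\cE|_{L_P}$.
\begin{enumerate}
\item For every fixed $j\ge0$ we have, on $L_P$,
\[\sigma\wedge R_j\sigma=u\nabla_P^{j+1}\Psi+(j+2)\nabla_P^j\Psi.\]
In particular this vector is lacunary.
\item Suppose that a non-zero lacunary vector $N$ satisfies quadratic equations with small coefficients, and that the projective variety they define contains no line. Then the projective map given by $N$ has degree at most $\beta+o(p)$.
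\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{poly}, equation \eqref{key} restricts to the case $j=0$ of part 1. Also \eqref{sys} restricts to $(\nabla_x+\tau_P\nabla_y)\sigma=\gamma_P\sigma$. Hence $\nabla_P(\sigma\wedge R_j\sigma)=\sigma\wedge R_{j+1}\sigma$. As $du/dx=1$, part 1 follows by induction.

For part 2, substitute $N=uN_1+N_0$ into one of the equations and clear denominators. The coefficients of $u^2$, $u$ and $1$ have degree at most $2p/3+o(p)$, so they vanish by separation. Thus the span of $N_0$ and $N_1$ satisfies all the equations, and these two vectors are dependent. So $N$ is proportional to a vector with short coordinates.
\end{proof}

In rank three, a \emph{covariant} is a non-zero linear or quadratic form $Q$ on $K^3$ with $\nabla Q\in KQ$. In rank two, it is a form $Q(\xi)=\xi\wedge X\xi$, where $X\neq0$ is a $K$-combination of small traceless endomorphisms and $\nabla X\in KX$.

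\begin{lemma}\label{cov}
If $Q$ is a covariant, then $Q(\sigma)=0$ for $\tau=v/u$.
\end{lemma}
\begin{proof}
Scale $Q$, or $X$ in rank two, so that its coordinates in an $F$-basis are coprime polynomials in $\tau$. Let $a$ be their largest degree. The factor of proportionality in the definition is then a polynomial in $\tau$ of degree at most one. Let $b\in\{1,2\}$ be the degree of the form $Q$. Since $\theta u=u$ and $\theta(v/u)=0$, the function $N=u^aQ(\sigma)$ satisfies the equation of Lemma \ref{scalar}. As $3\nmid b$, it is zero.
\end{proof}

\section{Systems of rank two and three}\label{ranks}

\begin{theorem}\label{two}
There is no system of rank two.
\end{theorem}
\begin{proof}
Replace $R$ by its traceless part, which does not change $\sigma\wedge R_j\sigma$. By Theorem \ref{bog} the slopes of $\End\cE$ are $o(p)$, so linear relations among small endomorphisms may be taken over $F$.

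We first find traceless $X_1,X_2,X_3$, polynomial in $\tau$, such that
\begin{itemize}
\item $\Delta=\tr(X_1[X_2,X_3])$ is a web of order at most three, and
\item each $\sigma\wedge X_i\sigma$ is lacunary on the lines $L_P$.
\end{itemize}
If $R_0,R_1,R_2$ are independent over $K$, they will do. Suppose that they are dependent. We cannot have $R_1\in KR_0$, by Lemmas \ref{nonzero} and \ref{cov}. So $X=[R_0,R_1]\ne0$ and $\nabla X=[R_0,R_2]\in KX$. By Lemma \ref{cov}, $\sigma\wedge X\sigma=0$ for $\tau=v/u$.

If $\tr X^2=0$, then $X$ is nilpotent and $\sigma$ spans its kernel. As $\tr(RX)=0$, this kernel is preserved by $R$, contradicting Lemma \ref{nonzero}. So $\tr X^2\ne0$, and we may take $X,R_0,R_1$.

By Lemma \ref{web}, at least $p-o(p)$ lines $L_P$ are not leaves of $\Delta$. Call them \emph{good}. Specialize $\tau$ to a constant for which $\Delta\neq0$, and clear denominators. This gives three independent traceless sections $Y_i$ of $(\End\cE)(o(p))$.

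Put $N_i=\sigma\wedge Y_i\sigma$. These are forms of a common degree $2\alpha+o(p)$. They satisfy the non-degenerate quadratic equation whose matrix is the inverse of $(\tr Y_iY_j)$. On a good line the $Y_i$ are combinations of the $X_j$ with small coefficients, so $(N_1,N_2,N_3)$ is lacunary. By Lemma \ref{lac}, the map $(N_1:N_2:N_3)$ on a good line has degree at most $2\alpha-p+o(p)$.

We now count the common zeros of the $N_i$. Enlarge $D$ to contain the small curve on which the $Y_i$ are dependent. Let $e$ be the degree of the divisorial part of the zeros of $\sigma$. By \eqref{psi}, $\Psi\neq0$ vanishes doubly along this divisor, up to a small correction. So $e\le p/6+o(p)$.

The greatest common divisor of the $N_i$ is twice this divisor plus a small one. Divide by it, and intersect two general linear combinations of the resulting forms. The total intersection number is at most $(4p/3-2e)^2+o(p^2)$.

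At least $p^2/3-ep-o(p^2)$ points of $Z$ lie outside $D$ and outside the removed divisor. Both curves are singular there, so each such point contributes at least $4$.

On each good line the resulting forms have at least $p-2e-o(p)$ common zeros, counted with multiplicity, and none of these is in $Z$. At a point on several good lines, the local intersection number is at least the sum of the orders along these lines minus $3$. Indeed, the local ring of at most three concurrent lines has codimension at most $3$ in its normalization.

This loss occurs only at rational points of $D$, so it totals $o(p^2)$. To see this, suppose that all $N_i$ vanish at a triple point outside $D$. Then $\sigma$ vanishes there, so it has multiplicity at least $p$. The $N_i$ would have multiplicity at least $2p$, which exceeds their degree.

With $\epsilon=\lim e/p\le1/6$, we have shown that
\[(4/3-2\epsilon)^2\ge4(1/3-\epsilon)+(1-2\epsilon).\]
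This says $4\epsilon^2+2\epsilon/3\ge5/9$, but the left side is at most $2/9$.
\end{proof}

\begin{theorem}\label{three}
There is no system of rank three with properties 1--3 of Proposition \ref{exist}.
\end{theorem}
\begin{proof}
Put $E=K^3$, and call a subspace \emph{horizontal} if $\nabla$ preserves it. We begin with two observations.

(a) \emph{There is no horizontal plane.} Its equation would be a linear covariant $\sum\tau^jQ_j$, with $Q_j$ defined over $F$. By Lemma \ref{cov} and separation, every $Q_j(\sigma)$ would vanish. This contradicts property 2.

(b) \emph{No horizontal line is defined over $F$.} Such a line would be preserved by $\nabla_x$ and $\nabla_y$. The image of $\sigma$ in the quotient is non-zero by property 2. After clearing denominators it would give a system of rank two, contradicting Theorem \ref{two}.

Let $\fA\subset\End E$ be the $K$-algebra generated by the $R_j$. It is stable under $\nabla$, and $R$ is not scalar by Lemma \ref{nonzero}. If $E$ is a simple $\fA$-module, then by Schur's lemma and the density theorem, $\fA$ is $\End E$ or a cubic field. So there are three cases.

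\medskip
\emph{Case 1: $\fA=\End E$.} Let $\cN$ be the space of quadratic forms spanned by the coordinates of the vectors $\xi\wedge R_j\xi$. It is horizontal. Its annihilator consists of the symmetric matrices $B$ with $R_jB=BR_j^{T}$ for all $j$.

The image of such a $B$ is $\fA$-invariant, so $B$ is zero or invertible. For two invertible ones, $B'B^{-1}$ commutes with $\fA$ and is therefore scalar. So the annihilator has dimension at most one. If it is spanned by $B\neq0$, then $Q(\xi)=\xi^TB^{-1}\xi$ is a covariant. It lies outside $\cN$, since $\tr(B^{-1}B)=3$, and $Q(\sigma)=0$ by Lemma \ref{cov}.

In either event, each product $\sigma_i\sigma_l$ is a $K$-combination of the coordinates of the $\sigma\wedge R_j\sigma$, evaluated at $\tau=v/u$. The common denominator of the coefficients is a web. By Lemmas \ref{web} and \ref{lac}, the vector $(\sigma_i\sigma_l)_{i\le l}$ is lacunary on a positive proportion of the lines $L_P$. It lies on the Veronese surface, which is defined by quadrics and contains no line. So on these lines it gives a map of degree at most $p/3+o(p)$. By property 3 the degree is $4p/3+o(p)$ on almost all of them, a contradiction.

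\medskip
\emph{Case 2: $\fA$ is a cubic field.} Then $\fA=K[R]$, and the characteristic polynomial $\chi$ of $R$ is irreducible over $F$. Let $r_1,r_2,r_3$ be its roots, and extend scalars to its splitting field. A derivation of a commutative algebra kills its idempotents. So $\nabla$ is diagonal in an eigenbasis of $R$, and $R_1=\operatorname{diag}(\partial r_i)$. Hence
\[\xi\wedge R_1\xi=\Lambda(\xi\wedge R\xi),\]
where $\Lambda$ is the diagonal operator on $\wedge^2E$ with entries $\lambda_{il}=\partial(r_i-r_l)/(r_i-r_l)$. This operator is Galois invariant, so in the original basis its entries lie in $F[\tau]$.

On $L_P$, Lemma \ref{lac} gives $u\nabla_P^2\Psi+3\nabla_P\Psi=\Lambda(u\nabla_P\Psi+2\Psi)$. By separation,
\[\nabla_P^2\Psi=\Lambda\nabla_P\Psi,\qquad 3\nabla_P\Psi=2\Lambda\Psi.\]
Differentiating the second equation and using both gives $(\Lambda^2-3\nabla\Lambda)\Psi=0$ on $L_P$. Now $\Psi\ne0$ has degree at most $p/3+o(p)$, and we show that it vanishes identically on only $o(p)$ lines $L_P$. Indeed, if it vanishes on $L_P$, then so does $\sigma\wedge R\sigma$, by Lemma \ref{lac}. On such a line $\sigma$ is an eigenvector of $R$ with a simple eigenvalue, which is small. The map $(\sigma_1:\sigma_2:\sigma_3)$ then has degree $o(p)$ there, and property 3 allows this for only $o(p)$ lines.

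So $\det(\Lambda^2-3\nabla\Lambda)$ vanishes on all but $o(p)$ of the lines $L_P$. By Lemma \ref{web} it is zero. Thus $\lambda_{il}^2=3\partial\lambda_{il}$ for some $i\neq l$. For $r=r_i-r_l$ this says $\partial^2(r^{-1/3})=0$, so all second partial derivatives of $r^{-1/3}$ vanish. The constants of $F$ are algebraically closed, so $r^{-1/3}$ is a polynomial of degree at most one with constant coefficients. In particular $r\in F$. The irreducible polynomials $\chi(T)$ and $\chi(T-r)$ share the root $r_i$, so they coincide. Comparing coefficients of $T^2$ gives $3r=0$, a contradiction.

\medskip
\emph{Case 3: $E$ is not a simple $\fA$-module.} In characteristic zero, a derivation preserves the radical $J$ of $\fA$ and kills its central idempotents. If $J\ne0$, then $JE$ is a proper non-zero horizontal submodule. If $J=0$, then an isotypic component of $E$ is such a submodule, because $\fA$ is not scalar. By (a) the submodule is a line $\langle e\rangle$, and by (b) it is not defined over $F$.

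The eigenvalue $r$ of $R$ on $e$ lies in $K$ and is algebraic over $F$, so $r\in F$. Its eigenspace is defined over $F$, and hence has dimension two. Let $\ell=0$ be an equation of this eigenspace over $F$. Then $R-r$ has rank one and kernel $\ell=0$. So the curvature $R^*$ of the dual connection preserves $\langle\ell\rangle$ and acts as a scalar on $E^*/\langle\ell\rangle$.

All the forms $\nabla^j\ell$ vanish on $e$. By (a), $\ell$ and $\nabla\ell$ are independent, so they span the annihilator of $e$. Since $e$ is not defined over $F$, the forms $\ell,\nabla_x\ell,\nabla_y\ell$ are a basis of $E^*$. Write $\nabla^2\ell=2\gamma\nabla\ell+c\ell$. Comparing coefficients in this basis shows that $\gamma$ and $c$ are polynomials in $\tau$ of degree at most one and two.

Replace the connection on $E^*$ by $\nabla-\gamma$. This keeps the horizontal subspaces and changes $R^*$ by a scalar. With $\ell_x=\nabla_x\ell$ and $\ell_y=\nabla_y\ell$ for the new connection, we now have
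\[\nabla^2\ell=(c_0+2c_1\tau+c_2\tau^2)\ell,\qquad R^*\ell=2w\ell\]
for some $c_0,c_1,c_2,w\in F$. It follows that
\[\nabla_x\ell_x=c_0\ell,\quad\nabla_y\ell_y=c_2\ell,\quad\nabla_x\ell_y=(c_1+w)\ell,\quad\nabla_y\ell_x=(c_1-w)\ell.\]
Therefore, modulo $\ell$,
\[R^*\ell_x\equiv(c_1-w)\ell_x-c_0\ell_y,\qquad R^*\ell_y\equiv c_2\ell_x-(c_1+w)\ell_y.\]
This action is scalar, so $c_0=c_1=c_2=0$. Then $\nabla^2\ell=0$, and the kernel of $\nabla\ell$ is a horizontal plane. This contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails, Proposition \ref{exist} provides a system of rank at most three. Rank one is excluded by Lemma \ref{nonzero}, rank two by Theorem \ref{two}, and rank three by Theorem \ref{three}.
\end{proof}

\section{Almost MDS codes}\label{codes}

A linear $[n,\kappa,d]$ code is \emph{almost MDS} if $d=n-\kappa$. This class contains the near-MDS codes. For $q>3$ and $\kappa\ge3$, Thas's theorem gives the bound $n\le2q+\kappa-2$, see \cite{dB} by de Boer and \cite{DL} by Dodunekov and Landgev. Over prime fields we can lower its main term.

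\begin{corollary}
There is an absolute constant $c>0$ such that, for every sufficiently large prime $p$, an almost MDS code over $\Fp$ of dimension $\kappa\ge3$ has length at most $(2-c)p+\kappa-3$.
\end{corollary}
\begin{proof}
Take $c<1$ as in Theorem \ref{main}. Shortening in $\kappa-3$ information positions gives a code of length $n'=n-\kappa+3$, dimension three and minimum distance at least $n'-3$. So every two-dimensional subspace of $\Fp^3$ contains at most three columns of its generator matrix. If a column is zero, or two columns are proportional, then counting along a pencil of lines gives $n'\le p+3$. Otherwise the columns form an $(n',3)$-arc, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
The proof is by compactness and gives no numerical value of $c$. It uses the primality of the order in Lemmas \ref{scalar} and \ref{web}, among other places. We make no claim for planes of non-prime order.
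\end{remark}

\end{document}
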